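\documentclass[11pt]{article}
\usepackage{fullpage}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{natbib}
\usepackage[colorlinks,citecolor=blue]{hyperref}

\newtheorem{Theorem}{Theorem}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Definition}[Theorem]{Definition}

\newcommand{\EE}{\mathbb{E}}
\newcommand{\II}{\mathbb{I}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\tcO}{\widetilde{\cO}}
\newcommand{\norm}[1]{\lVert #1\rVert}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\algbox}[1]{\begin{center}\fbox{\begin{minipage}{0.97\textwidth}#1\end{minipage}}\end{center}}

\title{Learning Probabilistic Context-Free Grammars\\ under Conditional Sampling}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
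\maketitle

\begin{abstract}
Conditional samples make it possible to test distributions over exponentially large domains, and to learn hidden Markov models, which appear intractable from ordinary samples. We show that their power extends from finite-state sources to recursive ones.

Every probabilistic context-free grammar of size $s$, restricted to strings of length $n$, can be learned to $\ell_1$ distance $\epsilon$ in time $(ns/\epsilon)^{\cO(\log^2 n)}$. The algorithm only asks for random completions of prefixes. It sees no parse trees and makes no assumption on the grammar, which may be arbitrarily ambiguous. It outputs an explicit next-symbol model. To our knowledge, no subexponential algorithm was known, and from ordinary samples the task is at least as hard as learning noisy parities.

The result holds for all probabilistic circuits whose scopes come from a known family of polynomial size. It also tolerates misspecification: the output is as close to the source, up to $\epsilon$, as any such circuit that the source dominates up to a polynomial factor.
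\end{abstract}

\section{Introduction}
\subsection{Background}
To test whether a given author wrote a document, one first needs the author's distribution over documents. This distribution lives on the set $[k]^n$ of length-$n$ strings over a $k$-symbol alphabet, so it cannot be tabulated. It has to be learned in a succinct form.

The classical model for strings with nested structure, such as sentences, programs and RNA sequences, is the \emph{probabilistic context-free grammar} (PCFG). Starting from an initial symbol, each nonterminal is independently rewritten by a random rule until only terminals remain. The string is observed, and its parse tree is not. The \emph{size} of the grammar is the total length of its rules. To \emph{learn} a distribution $p$ is to output a program that, with no further access to $p$, samples from and evaluates a distribution $\hat p$ with
\[
\norm{p-\hat p}_1\le\epsilon .
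\]

The problem goes back to \citet{Horning69}, who learned PCFGs in the limit by enumerating grammars. The inside--outside algorithm \citep{Baker79} is widely used but finds only local optima. Algorithms with guarantees either restrict the grammar \citep{Clark06,HsuKL12,ClarkF20} or are given the shapes of the parse trees \citep{Sakakibara90,CohenSCFU14}. From independent strings alone the problem is believed to be hard, since finite-state sources already encode noisy parities \citep{KearnsMRRSS94,MosselR05}. For the related problem of classifying strings under an arbitrary distribution, context-free grammars are cryptographically hard to learn even with membership queries \citep{AngluinK95}.

\subsection{Alternative models}
In the \emph{conditional-sampling} model of \citet{ChakrabortyFGM13} and \citet{CanonneRS15}, the algorithm names a set and receives a sample conditioned on that set. For a domain $\Omega$, \citet{FalahatgarJOPS15} tested identity with $\tcO(\epsilon^{-2})$ such samples and closeness with $\tcO(\epsilon^{-5}\log\log|\Omega|)$. The dependence on $|\Omega|$ is nearly optimal \citep{ChakrabortyCK24}, and it also suffices for estimating distances \citep{AdarFL25}. Very few conditional samples are thus needed to compare two sources of strings. We ask which sources can be learned from them efficiently.

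\citet{KakadeKMZ23} studied this question for \emph{prefix queries}, in which the set consists of all strings with a given prefix. This is the access one has to a language model that completes prompts. They learned hidden Markov models under a non-degeneracy condition. \citet{LiuM25} removed the condition. They learn every distribution in time polynomial in its \emph{rank}, the largest rank of a matrix of probabilities with rows indexed by prefixes and columns by suffixes. \citet{GolowichLS25} obtained an analogous result for low-rank matrices of logits, using logit queries.

Like the automaton learner of \citet{Angluin87}, these algorithms summarize a prefix by a low-dimensional state. A grammar has no such state. Binary palindromes are generated by one nonterminal, yet have rank $2^{n/2}$. As far as we know, the only methods available for general PCFGs, with or without conditional samples, took time exponential in the string length or in the size of the grammar.

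\subsection{New results}
We learn every PCFG of size $s$, conditioned on length $n$, from prefix queries in time
\[
(ns/\epsilon)^{\cO(\log^2n)} .
\]
No such bound is possible with ordinary samples unless noisy parities can be learned in quasi-polynomial time.

We prove this for a larger class, known as probabilistic circuits or sum-product networks \citep{PoonD11}. For functions $a,b$ of disjoint sets of coordinates, write $(a\otimes b)(x,y)=a(x)b(y)$.

\begin{Definition}
A \emph{circuit} of size $r$ consists of at most $r$ \emph{gates}. A gate $g$ is a distribution over $[k]^{R(g)}$, where the nonempty set $R(g)\subseteq[n]$ is its \emph{scope}. Gates with a singleton scope are arbitrary. Every other gate $g$ is a mixture of products $a\otimes b$ of gates whose scopes partition $R(g)$. One gate with scope $[n]$ is the output. The circuit is \emph{over} a family of sets $\cA$ if all its scopes belong to $\cA$.
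\end{Definition}

PCFGs are circuits over the intervals of $[n]$. Unions of boundedly many intervals cover tree-adjoining grammars and binary multiple context-free grammars of bounded fan-out. Rectangles of pixels cover the image models of \citet{PoonD11}. The learner knows $\cA$, but not which of its sets are used or how they are nested.

Let $p$ be any source, and let $q$ be any circuit of size $r$ over $\cA$ such that $q\le Dp$ pointwise. Theorem~\ref{thm:main} finds $\hat p$ with
\[
\norm{p-\hat p}_1\le\norm{p-q}_1+\epsilon
\qquad\text{in time}\qquad
\bigl(nkr|\cA|D/\epsilon\bigr)^{\cO(\log^2n)} .
\]
Learning a circuit is the case $q=p$. If $p$ is a mixture of $q$ with an $\eta$ fraction of arbitrary noise, one may take $D=1/(1-\eta)$. The theorem also yields a test that either rejects all grammars of a given size or produces a verified model of the source (Corollary~\ref{cor:test}).

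The algorithm is improper. It builds a grammar with signed weights and converts it to a next-symbol model, and it does not recover the original rules, which need not be identifiable. We do not know whether polynomial time is achievable, or whether the family $\cA$ or the condition $q\le Dp$ can be dispensed with.

Several ingredients are known. Exact evaluation of a nearby distribution is simulated as in \citet{LiuM25}. Circuits are balanced as in \citet{ValiantSBR83} and \citet{RazY08}. Linear algebra on exponentially long vectors is done by length-squared sampling \citep{FriezeKV04,Tang19}, and our samplers use importance resampling on a tree \citep[cf.][]{LindstenEtAl17}. Repeatedly fitting a residual with a query-based weak learner follows \citet{Jackson97}, and the outer loop is that of \citet{FrankW56}. Projecting onto learned subspaces, one tensor factor at a time, underlies agnostic learning of quantum tensor-network states \citep{BakshiEtAl25,CaroMS26,CedilloC26}. In those works all terms share one tree and one Euclidean norm. A grammar mixes exponentially many trees, and the error is measured in $\ell_1$. Our contribution is a recursion that changes both the tree and the norm at every level while losing only a fixed polynomial factor in accuracy.

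Section~\ref{sec:ref} constructs the norms, and Section~\ref{sec:learn} gives the recursion and the learner. The proofs are in the appendices.

\section{Reference measures}\label{sec:ref}
Assume $n,k\ge2$ and $0<\epsilon\le1$, and let
\[
N=\frac{nkr|\cA|D}{\epsilon},\qquad
\delta=\frac{\epsilon}{26n},\qquad
d=4\lceil\log_2n\rceil,\qquad
L=(|\cA|+1)^8,\qquad
\lambda=\frac{\delta}{32Dr^8}.
\]
The mass of a nonnegative function $\sigma$ is $|\sigma|=\sum_x\sigma(x)$. A query on a prefix of probability zero is answered from an arbitrary fixed distribution. Time is counted in operations on real numbers, with singular value decompositions at polynomial cost.

We begin with an example that shows what is needed. We then simplify the source and the circuit, and construct for each possible scope a measure that dominates all gates with that scope.

\subsection{Example: one hidden boundary}
Suppose a string consists of two independent phrases, and the boundary $i$ between them is random:
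\[
p=\sum_{i}\pi_i\,a_i\otimes b_i .
\]
If $i$ were fixed, $p$ would be a rank-one matrix, and any column would reveal $a_i$. In the mixture, the matrix at boundary $i$ is a rank-one term plus all the other terms, which can have exponential rank. We cannot extract $a_i$, so we cannot recursively learn it.

We can, however, pass down a weaker task. Let $w$ be any function correlated with $p$, for example the error of the current hypothesis. Then $w$ is correlated with some $a_i\otimes b_i$, and so the columns of $w$ at boundary $i$ are correlated with $a_i$. We recursively find explicit functions that account for the correlation of these columns with \emph{every} gate, and hence with $a_i$. We do the same for the rows, and multiply.

Correlation must be measured in a suitable norm. Gates typically occupy an exponentially small part of their domain, and two gates may have very different support sizes. We therefore need a measure $\beta$ such that $g/\beta$ is polynomially bounded for every gate $g$ with the given scope.

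\subsection{Simplifying the source and the circuit}
Estimating next-symbol probabilities, and remembering the estimates, gives exact access to a distribution near $p$.

\begin{Lemma}[Appendix~\ref{app:eval}]\label{lem:eval}
There is a random distribution $\tilde p$ that can be evaluated and sampled with $N^{\cO(1)}$ prefix queries per call, and satisfies $\tilde p(z)\ge(\delta/(2nk))^n$ for all $z$. With probability $\ge0.99$, $\tilde p\ge(1-\delta)p$ pointwise, and hence $\norm{p-\tilde p}_1\le2\delta$.
\end{Lemma}

The \emph{depth} of a gate is $0$ if its scope is a singleton, and otherwise is one more than the largest depth of a factor in its mixture. Let $\cR$ consist of the nonempty unions of at most four sets $A\setminus A'$ with $A,A'\in\cA\cup\{\emptyset\}$. Then $|\cR|\le L$. The next lemma is used only in the analysis.

\begin{Lemma}[Appendix~\ref{app:balance}]\label{lem:balance}
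For every circuit $q$ of size $r$ over $\cA$ there is a circuit $q'$ of size $16r^8$ and depth $\le d$ over $\cR$ with $\norm{q-q'}_1\le2\delta$, such that each gate $g$ of $q'$ satisfies $q\ge\frac{\delta}{16r^8}\,g\otimes o_g$ for some distribution $o_g$ over the coordinates outside $R(g)$.
\end{Lemma}

Suppose $q\le Dp$ and that the event in Lemma~\ref{lem:eval} holds. Except in Theorem~\ref{thm:main} and its corollaries, we now write $p$ for $\tilde p$ and $q$ for $q'$, and ``gate'' means a gate of $q'$. Thus for every gate,
\begin{equation}\label{eq:heavy}
p\ge\lambda\,g\otimes o_g .
\end{equation}

For $0\le j\le d$, a \emph{region of level $j$} is a set in $\cR$ that is either a singleton or a disjoint union of two regions $R_1,R_2$ of level $j-1$. The pair $(R_1,R_2)$ is a \emph{split} of the region, and there are at most $L$ splits. Copies of the same set at different levels count as different regions. The \emph{gates of} a region $R$ of level $j$ are those with scope $R$ and depth $\le j$. If $R$ is not a singleton, each gate of $R$ is a mixture of products $a\otimes b$, where $a$ and $b$ are gates of the two parts of some split. The output $q$ is a gate of the \emph{top region}, the set $[n]$ at level $d$.

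\subsection{Finding the reference measures}
Our measures will have unknown total mass. Weighted samples let us use them without normalizing.

\begin{Definition}
A nonnegative function $\sigma$ is \emph{samplable} if we have a routine that evaluates it, and a routine that outputs a random point $X$ and weight $\omega\ge0$ such that for all $x$,
\[
\EE[\omega\,\II_{X=x}]=\sigma(x)\qquad\text{and}\qquad\EE[\omega^2\,\II_{X=x}]\le\sigma(x).
\]
\end{Definition}
Since $|\sigma|^2=(\EE\omega)^2\le\EE\omega^2\le|\sigma|$, a samplable function has mass at most $1$.

\begin{Lemma}[Appendix~\ref{app:tools}]\label{lem:resample}
Averages and products $\sigma_1\otimes\sigma_2$ of samplable functions are samplable. If $\sigma$ is samplable, $\sigma'$ can be evaluated, $0\le\sigma'\le C\sigma$ and $|\sigma'|\le1/2$, then $\sigma'$ is samplable, using $\lceil2C\rceil$ samples of $\sigma$ per sample.
\end{Lemma}

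Whenever an algorithm below \emph{estimates} a number, it takes a median of means (Lemma~\ref{lem:mom}), with enough repetitions that with probability $\ge0.99$ all estimates in the entire run have their stated accuracy. Our lemmas concern the \emph{ideal run}, in which any inaccurate estimate is replaced by the true value. It coincides with the real run with probability $\ge0.99$.

The measures are built from the bottom up. If the gates of the smaller regions are dominated with factor $B$, the average of the product measures over all splits dominates the gates of $R$ with factor $LB^2$. To return to $B$, we use slices of $p$. By \eqref{eq:heavy}, fixing the coordinates outside $R$ to those of a random sample often leaves a slice that contains a sizable multiple of $g$.

\algbox{
Algorithm \textsc{Find-references}\\
\textbf{Input:} evaluation and sampling access to $p$.\\
\textbf{Parameters:} $m_1=\lceil\frac2\lambda\ln(1600r^8)\rceil$, $m_2=\lceil\log_2\frac4\lambda+n\log_2\frac{2nk}{\delta}\rceil$, $B=k+24m_1m_2/\lambda$.
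\begin{enumerate}
\item Draw $z^1,\dots,z^{m_1}$ from $p$. For each singleton region $R$, let $\beta_R$ be the uniform distribution.
\item For every other region $R$, in order of increasing level:
\begin{enumerate}
\item Let $\mu_R$ be the average of $\beta_{R_1}\otimes\beta_{R_2}$ over the splits of $R$.
\item For $l\in[m_1]$ and $i\in[m_2]$, let $\rho_{l,i}(x)=\min\bigl(2^ip(x,z^l_{[n]\setminus R}),\,LB^2\mu_R(x)\bigr)$. Estimate $|\rho_{l,i}|$ within $1$, and keep $\rho_{l,i}$ if the estimate is $\le5/\lambda$.
\item Let $\beta_R=\frac14\mu_R+\frac1B\sum_{\text{kept}}\rho_{l,i}$.
\end{enumerate}
\end{enumerate}
}

\begin{Lemma}[Appendix~\ref{app:ref}]\label{lem:ref}
Every $\beta_R$ is positive and samplable, and $\beta_{R_1}\otimes\beta_{R_2}\le4L\beta_R$ for every split of $R$. With probability $\ge0.99$, $g\le B\beta_R$ for every region $R$ and every gate $g$ of $R$.
\end{Lemma}

\section{Learning the circuit}\label{sec:learn}
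Fix measures with all the properties in Lemma~\ref{lem:ref}. We first define the objects that the recursion manipulates. We then describe two procedures that call each other, and finally the learner.

\subsection{Atoms and frames}
Let $\cH_R$ be the space of real functions on $[k]^R$ with
\[
\ip uw=\sum_x\frac{u(x)w(x)}{\beta_R(x)},\qquad\norm u^2=\ip uu .
\]
By Cauchy--Schwarz $\norm u_1\le\norm u$, and every gate of $R$ has $\norm g^2\le B$.

A \emph{target} is a function in $\cH_R$ that we can evaluate, possibly by calling $p$. The hypothesis, in contrast, must not call $p$. A \emph{formula} on a singleton region is a table of $k$ numbers. A formula on any other region is a linear combination of products $u_1\otimes u_2$ of formulas on the two parts of a split.

\begin{Definition}
An \emph{atom} of $R$ is a formula $u$ on $R$, together with a samplable $\sigma$ such that $u^2\le\beta_R\sigma$ pointwise. We view a list $U=(u_1,\dots,u_J)$ of atoms as the map $c\mapsto\sum_ic_iu_i$ from $\mathbb R^J$ to $\cH_R$. A \emph{frame} is a map $F=UT$, where $T$ is a $J\times J$ matrix, $\norm T_{\rm op}\le1$ and $\norm F_{\rm op}\le1$.
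\end{Definition}

An atom has $\norm u^2\le|\sigma|\le1$. A \emph{sample of the atom} is the pair $(X,\hat\omega)$, where $(X,\omega)$ is a sample of $\sigma$ and $\hat\omega=\omega u(X)/\sigma(X)$, with $0/0=0$.

\begin{Lemma}[Appendix~\ref{app:tools}]\label{lem:atoms}
\leavevmode
\begin{enumerate}
\item[(a)] Let $(X,\hat\omega)$ be a sample of an atom $u$ of $R$, and let $f$ take values in an inner-product space. Then $\EE[\hat\omega f(X)]=\sum_xu(x)f(x)$ and $\EE\norm{\hat\omega f(X)}^2\le\sum_x\beta_R(x)\norm{f(x)}^2$. In particular, for a target $w$, $\ip uw$ has an unbiased estimator with second moment $\le\norm w^2$.
\item[(b)] If $F$ is a frame and $c$ is a unit vector, then $Fc/2$ is an atom.
\item[(c)] If $u_1,u_2$ are atoms of the two parts of a split of $R$, then $u_1\otimes u_2/(2\sqrt L)$ is an atom of $R$.
\end{enumerate}
\end{Lemma}

Our remaining parameters are
\[
K=2304L^2B^3,\qquad
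\tau=\frac{\delta^3}{8000B},\qquad
\theta_j=\tau^2K^{j-d},\qquad
\xi=\sqrt{\frac{\theta_0}{6K}} .
\]
At level $j$, the procedures may overlook squared correlations smaller than about $\theta_j$. It is essential that $\theta_j/\theta_{j-1}=K$ does not depend on the accuracy. A recursion that needed $\theta_{j-1}=\theta_j^2$ would take exponential time. Frames contain $\mathrm{poly}(1/\theta_0)$ atoms, so no error bound may grow with the size of a frame.

\subsection{Finding a frame}
Given several targets, \textsc{Find-frame} returns a frame in which every gate has a substitute. The substitute need not be close to the gate, but it has nearly the same inner products with the targets. The procedure repeatedly subtracts from a target the part explained by the atoms found so far, and asks \textsc{Find-atom} for an atom correlated with the remainder.

For a list $U$ with Gram matrix $G=U^*U$, the remainder of $w$ is $Qw$, where
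\begin{equation}\label{eq:Q}
Q=(I+UU^*)^{-1}=I-U(I+G)^{-1}U^* .
\end{equation}

\algbox{
Algorithm \textsc{Find-frame}\\
\textbf{Input:} region $R$, targets $w_1,\dots,w_m\in\cH_R$.\\
\textbf{Parameters:} $J=\lceil8Km/\theta_0\rceil$, $\zeta=\xi/(4J^2)$.
\begin{enumerate}
\item If $R$ is a singleton, return the $k$ atoms $\II_{x=a}/\sqrt k$, $a\in[k]$, with $T=I$.
\item Let $U$ contain only the zero atom. Pick $t^*$ uniformly from $\{0,\dots,J-1\}$. Repeat $t^*$ times:
\begin{enumerate}
\item Pick $l\in[m]$ uniformly. Estimate each entry of $G$ within $\zeta$ and each entry of $U^*w_l$ within $\zeta\norm{w_l}$, obtaining a symmetric matrix $\tilde G$ and a vector $\tilde s$.
\item Append \textsc{Find-atom}$(R,\tilde w)$ to $U$, where $\tilde w=w_l-U(I+\tilde G)^{-1}\tilde s$.
\end{enumerate}
\item Compute $\tilde G$ in the same way for the final list, and return $F=UT$ with $T=(2I+\tilde G)^{-1/2}$.
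\end{enumerate}
}

\begin{Lemma}[Appendix~\ref{app:frame}]\label{lem:frame}
Let $R$ have level $j$. \textsc{Find-frame} returns a frame $F$. For every gate $g$ of $R$ there is a random vector $c$ such that $\hat g=Fc$ always satisfies $\norm c^2\le3B$ and $\norm{g-\hat g}^2\le B$, and
\[
\EE\sum_{l=1}^m\ip{g-\hat g}{w_l}^2\le5\theta_j\sum_{l=1}^m\norm{w_l}^2 .
\]
\end{Lemma}

\subsection{Finding a correlated atom}
Let $w\in\cH_R$, let $(R_1,R_2)$ be a split of $R$, and abbreviate $\beta_i=\beta_{R_i}$. The space $\cH_R$ does not factor across the split, so we move $w$ to $\cH_{R_1}\otimes\cH_{R_2}$, whose inner product has $\beta_1\otimes\beta_2$ in place of $\beta_R$. Let $W=w\cdot(\beta_1\otimes\beta_2)/\beta_R$. Inner products and norms that involve $W$ are always taken in the product space. By Lemma~\ref{lem:ref},
\begin{equation}\label{eq:W}
\ip vW=\ip vw\ \text{ for all }v,\qquad\text{and}\qquad\norm W^2\le4L\norm w^2 .
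\end{equation}
Define the columns $W_y=W(\cdot,y)/\beta_2(y)\in\cH_{R_1}$ and the rows $W^x=W(x,\cdot)/\beta_1(x)\in\cH_{R_2}$. Then $W$ acts as an operator by $Wb=\sum_yb(y)W_y$, its adjoint is $W^*a=\sum_xa(x)W^x$, and $\ip{a\otimes b}W=\ip a{Wb}$. Its Hilbert--Schmidt norm is $\norm W$:
\begin{equation}\label{eq:HS}
\norm W^2=\sum_y\beta_2(y)\norm{W_y}^2=\sum_x\beta_1(x)\norm{W^x}^2 .
\end{equation}

The procedure finds a frame $F_1$ for a sample of the columns. It then finds a frame $F_2$ for approximations to the columns of $W^*F_1$. In both calls the expected total squared norm of the targets is $\cO(\norm W^2)$, however many targets there are. This keeps the sizes of the frames out of the error.

\algbox{
Algorithm \textsc{Find-atom}\\
\textbf{Input:} non-singleton region $R$, target $w\in\cH_R$.\\
\textbf{Parameters:} $m=\lceil1/\theta_0\rceil$.
\begin{enumerate}
\item Pick a split $(R_1,R_2)$ uniformly, and form $W$.
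\item Draw $m$ samples $(Y_l,\omega_l)$ of $\beta_2$. Run \textsc{Find-frame} on $R_1$ with targets $w_l=\omega_lW_{Y_l}/\sqrt m$. Let $F_1=U_1T_1$ be the result, and let $J_1$ be its number of atoms.
\item For the $i$th atom of $U_1$, let $v_i$ be the average of $\hat\omega W^X$ over $mJ_1$ samples $(X,\hat\omega)$ of that atom. Let $V=(v_1,\dots,v_{J_1})$. Run \textsc{Find-frame} on $R_2$ with the columns $w'_1,\dots,w'_{J_1}$ of $VT_1$ as targets. Let $F_2=U_2T_2$ be the result.
\item Estimate the entries of $U_1^*WU_2$ accurately enough to obtain $M=F_1^*WF_2$ within $\xi\norm W$ in operator norm. Let $c_1,c_2$ be top left and right unit singular vectors of the estimate of $M$.
\item Return $u=(F_1c_1\otimes F_2c_2)/(8\sqrt L)$.
\end{enumerate}
}

\begin{Lemma}[Appendix~\ref{app:atom}]\label{lem:atom}
Let $R$ have level $j$. \textsc{Find-atom} returns an atom $u$, and for every gate $g$ of $R$,
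\[
\ip gw^2\le K\,\EE\ip uw^2+\theta_j\norm w^2 .
\]
\end{Lemma}

\subsection{Proposed learner}
Let $\beta$ be the measure of the top region, and write $h_-=\min(h,0)$ and $h_+=\max(h,0)$. We minimize a smoothed $\ell_1$ distance, with a penalty that forces $h$ to be nearly a distribution:
\[
\cL(h)=\sum_z\sqrt{(h(z)-p(z))^2+\delta^2\beta(z)^2}
+\frac1{\delta^2}\Bigl(\norm{h_-}^2+\bigl(\textstyle\sum_zh(z)-1\bigr)^2\Bigr).
\]
Its gradient in the space of the top region is
\[
\nabla\cL(h)=\beta\cdot\frac{h-p}{\sqrt{(h-p)^2+\delta^2\beta^2}}
+\frac2{\delta^2}\Bigl(h_-+\bigl(\textstyle\sum_zh(z)-1\bigr)\beta\Bigr).
\]
A formula can be summed over any set of coordinates in time linear in its size, by summing the corresponding tables. Hence $\nabla\cL(h)$ is a target whenever $h$ is a formula, and we can compute $h(x)=\sum_yh(xy)$ for every prefix $x$.

\algbox{
Algorithm \textsc{Learn-circuit}\\
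\textbf{Input:} $n,k,r,\cA,D,\epsilon$, and prefix queries to the source.
\begin{enumerate}
\item Replace the source by the distribution in Lemma~\ref{lem:eval}, and run \textsc{Find-references}.
\item Set $h=0$. Repeat $\lceil\tau^{-1}\ln\tau^{-1}\rceil$ times:
\begin{enumerate}
\item Run \textsc{Find-frame} on the top region with the single target $w=-\nabla\cL(h)$, obtaining $F$.
\item Estimate $F^*w$ within $\xi\norm w$ in Euclidean norm. Let $c$ be a unit vector in the direction of the estimate, and let $v=\sqrt{3B}\,Fc$.
\item Replace $h$ by $(1-\tau)h+\tau v$.
\end{enumerate}
\item Output the model $\hat p(a\mid x)=h(xa)_+/\sum_{b\in[k]}h(xb)_+$, taken to be uniform if the sum is $0$.
\end{enumerate}
}

\begin{Theorem}[Appendix~\ref{app:main}]\label{thm:main}
For every distribution $p$ over $[k]^n$, \textsc{Learn-circuit} uses $N^{\cO(\log^2n)}$ time and prefix queries. Its output $\hat p$ can be sampled and evaluated within the same time, without access to $p$. If $q$ is a circuit of size $r$ over $\cA$ and $q\le Dp$, then with probability $\ge0.95$,
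\[
\norm{p-\hat p}_1\le\norm{p-q}_1+\epsilon .
\]
\end{Theorem}

\begin{Corollary}[Appendix~\ref{app:cor}]\label{cor:pcfg}
Let a PCFG have size and alphabet size at most $s$. Its distribution conditioned on length $n$ can be learned from prefix queries to $\ell_1$ distance $\epsilon$, with probability $\ge0.95$, in time $(ns/\epsilon)^{\cO(\log^2n)}$. The same holds for its unconditioned distribution, provided its strings are longer than $n$ with probability at most $\epsilon/8$.
\end{Corollary}

By Markov's inequality, a grammar with expected string length $\ell$ satisfies the last condition for $n=\lceil8\ell/\epsilon\rceil$. Finally, the output can be checked, so the assumption on the source need not be taken on trust.

\begin{Corollary}[Appendix~\ref{app:cor}]\label{cor:test}
There is a test with running time $(nkr|\cA|/\epsilon)^{\cO(\log^2n)}$ that outputs either \texttt{reject} or a model $\hat p$. For every $p$, with probability $\ge0.9$ both of the following hold. If $p$ is a circuit of size $r$ over $\cA$, the test does not reject. If the test does not reject, then $\norm{p-\hat p}_1\le\epsilon$.
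\end{Corollary}

\appendix
\section{Tools}\label{app:tools}
The following standard fact is a consequence of Chebyshev's and Hoeffding's inequalities. The estimator does not need to know $v$, so the algorithms never need the norm of a target.

\begin{Lemma}[Median of means]\label{lem:mom}
Let $\EE Z^2\le v^2$. The median of $\cO(\log\frac1\gamma)$ independent averages of $\lceil4/\zeta^2\rceil$ copies of $Z$ is within $\zeta v$ of $\EE Z$ with probability $\ge1-\gamma$.
\end{Lemma}

\begin{proof}[Proof of Lemma~\ref{lem:resample}]
For an average, run the sampler of a uniformly chosen term. For a product, run the two samplers independently and multiply the weights.

For the last claim, draw $m=\lceil2C\rceil$ samples $(X_i,\omega_i)$ of $\sigma$, and let $\omega_i'=\omega_i\sigma'(X_i)/\sigma(X_i)$. Then
\[
\EE[\omega_i'\II_{X_i=x}]=\sigma'(x),\qquad\EE[(\omega_i')^2\II_{X_i=x}]\le C\sigma'(x).
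\]
Output the weight $\omega=\frac1m\sum_i\omega_i'$, and the point $X=X_i$ with probability $\omega_i'/(m\omega)$. If $\omega=0$, the point is arbitrary. Then $\EE[\omega\II_{X=x}]=\frac1m\sum_i\EE[\omega_i'\II_{X_i=x}]=\sigma'(x)$, and
\[
\EE[\omega^2\II_{X=x}]=\frac1{m^2}\sum_{i,l}\EE[\omega_i'\omega_l'\II_{X_i=x}]
\le\sigma'(x)\Bigl(\frac Cm+|\sigma'|\Bigr)\le\sigma'(x).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:atoms}]
(a) We have $\EE[\hat\omega\II_{X=x}]=u(x)$ and $\EE[\hat\omega^2\II_{X=x}]\le u(x)^2/\sigma(x)\le\beta_R(x)$. Sum over $x$. For the inner product, take $f=w/\beta_R$.

(b) Let $v=Fc=\sum_{i=1}^J(Tc)_iu_i$, and let $\sigma_i$ accompany $u_i$. Put $\sigma'=v^2/(4\beta_R)$, so that $(v/2)^2=\beta_R\sigma'$ and $|\sigma'|=\norm v^2/4\le1/4$. Since $\norm{Tc}\le1$, Cauchy--Schwarz gives $v^2\le\sum_iu_i^2\le\beta_R\sum_i\sigma_i$. Thus $\sigma'$ is at most $J$ times the average of the $\sigma_i$, and is samplable by Lemma~\ref{lem:resample}.

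(c) By Lemma~\ref{lem:ref}, $(u_1\otimes u_2)^2/(4L)\le\beta_R\cdot(\sigma_1\otimes\sigma_2)$.
\end{proof}

\section{Reference measure proofs}
\subsection{Proof of Lemma~\ref{lem:eval}}\label{app:eval}
Let $\zeta=\delta/(nk)$. For each prefix $x$, let $f(\cdot\mid x)$ be the empirical distribution of the next symbol in $\cO(\zeta^{-2}n\log k)$ queries on $x$. Define
\[
\tilde p(a\mid x)=\frac{f(a\mid x)+\zeta}{1+k\zeta}\ge\frac\zeta2 .
\]
The queries on $x$ are made when $x$ is first needed, and the result is stored. This is equivalent to drawing all of $\tilde p$ in advance. An evaluation or a sample involves $n$ prefixes.

There are at most $2k^n$ pairs $(x,a)$. By Hoeffding's inequality and the union bound, with probability $\ge0.99$ we have $f(a\mid x)+\zeta\ge p(a\mid x)$ whenever $p(x)>0$. In that case $\tilde p\ge(1+\delta/n)^{-n}p\ge(1-\delta)p$. \qed

\subsection{Proof of Lemma~\ref{lem:balance}}\label{app:balance}
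A gate $g$ is sampled by growing a random \emph{parse tree}. The root is labeled $g$. A node with a non-singleton scope independently picks a product $a\otimes b$ from its mixture and receives children labeled $a$ and $b$. Each leaf draws a symbol. Distinct nodes have distinct scopes, so a gate appears at most once. Given that a gate appears, its subtree is a parse tree of that gate, independent of the rest.

\paragraph{Reducing the depth.}
If $h\ne g$ appears in the tree of $g$ with positive probability, let $g/h$ be the distribution of the symbols in $R(g)\setminus R(h)$ given that it appears. A factor $g/g$ below is to be omitted. Call the distributions $g$ and $g/h$ \emph{pieces}, and call the cardinality of a scope its size. There are at most $r^2$ pieces. We claim that every piece of size $m\ge2$ is a mixture of products of at most five pieces, each of size $\le m/2$.

Consider first a gate $g$. The nodes of size $>m/2$ form a path from the root. Let $v$ be the last of them. It is not a leaf, so let $a,b$ be its children. For a triple of gates with $|R(v)|>m/2\ge|R(a)|,|R(b)|$, this outcome occurs exactly when $v$ appears and picks $a\otimes b$. Given the outcome, the symbols have distribution $(g/v)\otimes a\otimes b$, and all three factors have size $\le m/2$.

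Next consider $g/h$, and condition on $h$ appearing. Let $v$ be the last node on the path from $g$ to $h$ with $|R(v)\setminus R(h)|>m/2$. Let $a$ be its child on the path and $b$ its other child. For a triple that can arise in this way, the outcome occurs exactly when $v$ appears, has children $a$ and $b$, and $h$ appears in the subtree of $a$. Given the outcome, the symbols have distribution $(g/v)\otimes(a/h)\otimes b$. The first two factors have size $\le m/2$, and $b$ has size $\le m$. If $b$ is not a leaf, expand it by the first case. This proves the claim.

Take as new gates all products of at most four pieces with disjoint scopes. There are at most $(r^2+1)^4\le16r^8$ of them, and their scopes lie in $\cR$. A product of five pieces is formed by four binary products. Thus the size halves at least once in every four levels, and the new circuit computes $q$ with depth $\le4\log_2n$.

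\paragraph{Removing rare gates.}
Consider the random parse tree of the output of the new circuit. Call it \emph{valid} if it contains no deleted gate, where initially no gate is deleted. As long as an undeleted gate $g$ has
\[
\Pr(\text{the tree is valid and contains }g)<\frac{\delta}{16r^8},
\]
delete it. Each deletion lowers the probability of validity by less than $\delta/(16r^8)$. Hence this probability stays $\ge1-\delta$, and the output is never deleted.

For each remaining gate $g$, let $g'$ be the distribution of its symbols given that its own parse tree contains no deleted gate. If $g$ is not a leaf, $g'$ is a mixture of products $a'\otimes b'$, where $a\otimes b$ occurs in the mixture of $g$. So the gates $g'$ form a circuit of no larger size or depth. Its output $q'$ satisfies $q\ge(1-\delta)q'$, and therefore $\norm{q-q'}_1\le2\delta$. The event that the tree is valid and contains $g$ has probability $\ge\delta/(16r^8)$. Given this event, the symbols in $R(g)$ have distribution $g'$ and are independent of the others. \qed

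\subsection{Proof of Lemma~\ref{lem:ref}}\label{app:ref}
We use induction on the level. The claims are clear for singletons, as $B\ge k$. For other regions, $\mu_R$ is positive and samplable by Lemma~\ref{lem:resample}. If $(X,\omega)$ is a sample of $\mu_R$, then $\omega\rho_{l,i}(X)/\mu_R(X)$ has mean $|\rho_{l,i}|$ and second moment $\le L^2B^4$, so the masses can be estimated by Lemma~\ref{lem:mom}.

A kept function has mass $\le6/\lambda$. Hence
\[
|\beta_R|\le\frac14+\frac{6m_1m_2}{\lambda B}\le\frac12,\qquad
\beta_R\le\Bigl(\frac14+m_1m_2LB\Bigr)\mu_R\le LB^2\mu_R ,
\]
and $\beta_R$ is samplable by Lemma~\ref{lem:resample}. For every split, $\beta_{R_1}\otimes\beta_{R_2}\le L\mu_R\le4L\beta_R$.

Now fix a gate $g$. Let $y$ denote the coordinates outside its scope, with marginal probability $p(y)>0$. By \eqref{eq:heavy}, $s(y)=\lambda o_g(y)/p(y)$ lies in $[0,1]$, and its mean under $p$ is $\lambda$. So $s(y)\ge\lambda/2$ with probability $\ge\lambda/2$. By the choice of $m_1$ and the union bound, with probability $\ge0.99$ each of the at most $16r^8$ gates has a sample $z^l$ whose outside part $y$ satisfies $s(y)\ge\lambda/2$. Assume this holds.

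Let $g$ be a gate of $R$, and take its $l$ and $y$. By the lower bound in Lemma~\ref{lem:eval}, some $i\in[m_2]$ has $2/\lambda\le2^ip(y)<4/\lambda$. Then \eqref{eq:heavy} gives
\[
2^ip(x,y)\ge2^ip(y)s(y)g(x)\ge g(x).
\]
By induction, each product in the mixture of $g$ is at most $B^2\beta_{R_1}\otimes\beta_{R_2}$ for some split, so $g\le LB^2\mu_R$. Thus $g\le\rho_{l,i}$. Since $|\rho_{l,i}|\le2^ip(y)<4/\lambda$, this function is kept, and $g\le B\beta_R$. \qed

\section{Learning proofs}
Lemmas~\ref{lem:frame} and~\ref{lem:atom} are proved together by induction on the level. Lemma~\ref{lem:frame} for a non-singleton region uses Lemma~\ref{lem:atom} for the same region, which uses Lemma~\ref{lem:frame} one level lower. All regions of level $0$ are singletons.

\subsection{Proof of Lemma~\ref{lem:frame}}\label{app:frame}
For a singleton, $\II_{x=a}/\sqrt k$ is an atom with $\sigma=\II_{x=a}$. These atoms form an orthonormal basis, and we take $\hat g=g$. Assume from now on that $R$ is not a singleton.

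\paragraph{The substitute.}
The list has at most $J$ atoms, so $\norm U_{\rm op}\le\sqrt J$ and $\norm{\tilde G-G}_{\rm op}\le J\zeta\le1/2$. In step 3 it follows that
\[
I+G\preceq T^{-2}\preceq3(I+G).
\]
The first inequality gives $T^2+TGT\preceq I$, so $F$ is a frame. With $Q$ as in \eqref{eq:Q} for the final list, let
\[
\hat g=(I-Q)g=Fc,\qquad c=T^{-1}(I+G)^{-1}U^*g .
\]
Since $0\preceq Q\preceq I$, we have $\norm{g-\hat g}^2=\norm{Qg}^2\le B$. The second inequality gives $\norm c^2\le3\ip g{(I-Q)g}\le3B$.

\paragraph{One iteration.}
Imagine that the loop runs $J$ times and that $t^*$ is chosen afterwards. Let $Q_t$ be the operator after $t$ iterations, and let
\[
S=\sum_l\norm{w_l}^2,\qquad\Phi_t=\sum_l\ip{w_l}{Q_tw_l}\in[0,S].
\]
Suppose iteration $t+1$ picks $l$ and appends $u$, and put $w=Q_tw_l$. By the Sherman--Morrison formula,
\[
Q_{t+1}=Q_t-\frac{(Q_tu)(Q_tu)^*}{1+\ip u{Q_tu}} .
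\]
The denominator is at most $2$, so
\begin{equation}\label{eq:drop}
\ip uw^2\le2(\Phi_t-\Phi_{t+1}).
\end{equation}

The function $\tilde w$ is close to $w$. Indeed, $(I+\tilde G)^{-1}$ has norm $\le2$ and differs from $(I+G)^{-1}$ by at most $2J\zeta$. Also $\norm{U^*w_l}\le\sqrt J\norm{w_l}$ and $\norm{\tilde s-U^*w_l}\le\sqrt J\zeta\norm{w_l}$. Therefore
\[
\norm{\tilde w-w}\le\sqrt J\bigl(2\sqrt J\zeta+2J\zeta\sqrt J\bigr)\norm{w_l}\le\xi\norm{w_l}.
\]
Apply Lemma~\ref{lem:atom} to $\tilde w$, with expectations conditioned on everything before that call:
\begin{align*}
\ip gw^2
&\le2\ip g{\tilde w}^2+2B\xi^2\norm{w_l}^2\\
&\le2K\,\EE\ip u{\tilde w}^2+\bigl(2\theta_j(1+\xi)^2+2B\xi^2\bigr)\norm{w_l}^2\\
&\le4K\,\EE\ip uw^2+\bigl(4K\xi^2+2\theta_j(1+\xi)^2+2B\xi^2\bigr)\norm{w_l}^2\\
&\le8K\,\EE[\Phi_t-\Phi_{t+1}]+4\theta_j\norm{w_l}^2 .
\end{align*}
The last line uses \eqref{eq:drop}, $B\le K$, $6K\xi^2=\theta_0\le\theta_j$ and $2(1+\xi)^2\le3$.

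\paragraph{Averaging.}
The index $l$ is uniform and independent of $Q_t$. Taking full expectations and averaging over $0\le t<J$,
\[
\frac1m\,\EE\sum_l\ip g{Q_{t^*}w_l}^2\le\frac{8KS}J+\frac{4\theta_jS}m\le\frac{5\theta_jS}m .
\]
Finally, $\ip g{Q_{t^*}w_l}=\ip{g-\hat g}{w_l}$ because $Q_{t^*}$ is self-adjoint. \qed

\subsection{Proof of Lemma~\ref{lem:atom}}\label{app:atom}
The output is an atom by Lemma~\ref{lem:atoms}(b) and (c). Each entry of $U_1^*WU_2$ has an unbiased estimator with second moment $\le\norm W^2$, obtained from independent samples of the two atoms as in Lemma~\ref{lem:atoms}(a). If the lists have $J_1$ and $J_2$ atoms, entrywise accuracy $\xi\norm W/\sqrt{J_1J_2}$ suffices for step 4.

The gate $g$ is a mixture of products, so one of them satisfies $|\ip{a\otimes b}w|\ge|\ip gw|$. Its split is picked with probability $\ge1/L$. Let $\EE'$ denote expectation given this event. Let $\hat a=F_1c$ and $\hat b=F_2c'$ be the substitutes from Lemma~\ref{lem:frame}. By \eqref{eq:W},
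\begin{equation}\label{eq:three}
\ip{a\otimes b}w=\ip{\hat a}{W\hat b}+e_1+e_2,\qquad
e_1=\ip{a-\hat a}{Wb},\qquad e_2=\ip{W^*\hat a}{b-\hat b}.
\end{equation}

\paragraph{The term $e_1$.}
By \eqref{eq:HS}, $\EE'\sum_l\norm{w_l}^2\le\norm W^2$. Let $s_l=b(Y_l)/(\sqrt m\,\beta_2(Y_l))$. Since $b\le B\beta_2$, we have $\sum_ls_l^2\le B^2$. The vector $\sum_ls_lw_l$ is an average of $m$ independent vectors with mean $Wb$ and second moment $\le B^2\norm W^2$. Hence
\[
\EE'\Bigl\lVert Wb-\sum_ls_lw_l\Bigr\rVert^2\le B^2\theta_0\norm W^2 .
\]
By Cauchy--Schwarz and $\norm{a-\hat a}^2\le B$,
\[
e_1^2\le2B^2\sum_l\ip{a-\hat a}{w_l}^2+2B\Bigl\lVert Wb-\sum_ls_lw_l\Bigr\rVert^2 .
\]
Lemma~\ref{lem:frame}, applied given the targets, yields
\[
\EE'e_1^2\le(10B^2\theta_{j-1}+2B^3\theta_0)\norm W^2\le12B^3\theta_{j-1}\norm W^2 .
\]

\paragraph{The term $e_2$.}
Condition on $F_1$, and let $u_i$ be its atoms. By Lemma~\ref{lem:atoms}(a) and \eqref{eq:HS}, $v_i$ has mean $W^*u_i$ and variance $\le\norm W^2/(mJ_1)$. So
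\[
\Delta=VT_1-W^*F_1=(V-W^*U_1)T_1
\]
has mean zero and $\EE'\norm\Delta_{\rm HS}^2\le\theta_0\norm W^2$. Since $\norm{F_1}_{\rm op}\le1$, we also have $\norm{W^*F_1}_{\rm HS}\le\norm W$. It follows that $\EE'\sum_i\norm{w_i'}^2\le2\norm W^2$.

Now $W^*\hat a=VT_1c-\Delta c$ with $\norm c^2\le3B$, and $\norm{b-\hat b}^2\le B$. Thus
\[
e_2^2\le6B\sum_i\ip{b-\hat b}{w_i'}^2+6B^2\norm\Delta_{\rm HS}^2 ,
\]
and Lemma~\ref{lem:frame} gives
\[
\EE'e_2^2\le(60B\theta_{j-1}+6B^2\theta_0)\norm W^2\le66B^3\theta_{j-1}\norm W^2 .
\]

\paragraph{The main term.}
We have $|\ip{\hat a}{W\hat b}|=|c^\top Mc'|\le3B\norm M_{\rm op}$. By the accuracy of step 4,
\[
\norm M_{\rm op}\le c_1^\top Mc_2+2\xi\norm W=8\sqrt L\,\ip uw+2\xi\norm W .
\]
Substituting into \eqref{eq:three},
\[
|\ip gw|\le24B\sqrt L\,|\ip uw|+6B\xi\norm W+|e_1|+|e_2| .
\]
Square, take expectations, and use $\xi^2\le\theta_{j-1}$:
\begin{align*}
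\ip gw^2&\le4\Bigl(576B^2L\,\EE'\ip uw^2+114B^3\theta_{j-1}\norm W^2\Bigr)\\
&\le2304B^2L^2\,\EE\ip uw^2+1824LB^3\theta_{j-1}\norm w^2 .
\end{align*}
The second line uses $\EE'\ip uw^2\le L\,\EE\ip uw^2$ and \eqref{eq:W}. Both $2304B^2L^2$ and $1824LB^3$ are at most $K$, and $K\theta_{j-1}=\theta_j$. \qed

\subsection{Proof of Theorem~\ref{thm:main}}\label{app:main}
Write $p_0$ and $q_0$ for the source and circuit in the theorem, and keep $p$ and $q$ for their replacements from Lemmas~\ref{lem:eval} and~\ref{lem:balance}. Consider the ideal run, and assume the events in Lemmas~\ref{lem:eval} and~\ref{lem:ref}.

\paragraph{The loss becomes small.}
The function $\cL$ is convex. The second derivative of $t\mapsto\sqrt{t^2+\delta^2\beta(z)^2}$ is at most $1/(\delta\beta(z))$, and $|\sum_zf(z)|\le\norm f$ for all $f$. Hence
\begin{equation}\label{eq:smooth}
\cL(h+f)\le\cL(h)+\ip{\nabla\cL(h)}f+3\delta^{-2}\norm f^2 .
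\end{equation}
Throughout the loop, $\norm h$ and $\norm v$ are at most $\sqrt{3B}$. As $\norm\beta\le1$,
\[
\norm w\le1+2\delta^{-2}\bigl(2\sqrt{3B}+1\bigr)\le10\sqrt B\,\delta^{-2}.
\]

Fix an iteration, and let $\hat q$ be the substitute for $q$ in $F$. Then
\[
\ip vw\ge\sqrt{3B}\bigl(\norm{F^*w}-2\xi\norm w\bigr)\ge\ip{\hat q}w-2\sqrt{3B}\,\xi\norm w\ge\ip qw-e ,
\]
where $e=|\ip{q-\hat q}w|+2\sqrt{3B}\,\xi\norm w$. We have $\theta_d=\tau^2$ and $12B\xi^2\le2\tau^2$. So by Lemma~\ref{lem:frame}, given the past,
\[
\EE e\le(\sqrt5+\sqrt2)\,\tau\norm w\le40B\tau\delta^{-2}.
\]
Convexity gives $\ip w{q-h}\ge\cL(h)-\cL(q)$. Apply \eqref{eq:smooth} with $f=\tau(v-h)$, for which $\norm f^2\le12B\tau^2$:
\[
\cL(h+f)-\cL(q)\le(1-\tau)\bigl(\cL(h)-\cL(q)\bigr)+\tau e+36B\tau^2\delta^{-2}.
\]
Let $\Gamma_t$ be the positive part of $\cL(h)-\cL(q)$ after $t$ iterations. Since $e\ge0$,
\[
\EE\Gamma_{t+1}\le(1-\tau)\EE\Gamma_t+76B\tau^2\delta^{-2},\qquad\Gamma_0\le\cL(0)\le3\delta^{-2}.
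\]
At the end of the loop, $\EE\Gamma_t\le79B\tau\delta^{-2}\le\delta/100$. As $q$ is a distribution, $\cL(q)\le\norm{p-q}_1+\delta$. By Markov's inequality, with probability $\ge0.99$ the final formula satisfies
\begin{equation}\label{eq:final}
\cL(h)\le\norm{p-q}_1+2\delta\le4 .
\end{equation}

\paragraph{From the formula to a distribution.}
By \eqref{eq:final},
\[
\norm{p-h}_1\le\norm{p-q}_1+2\delta,\qquad\norm{h_-}_1\le2\delta,\qquad\Bigl|\sum_zh(z)-1\Bigr|\le2\delta .
\]
Hence the distribution $p^*=h_+/|h_+|$ satisfies $\norm{h-p^*}_1\le6\delta$.

For nonnegative vectors $f$ and $f'\ne0$ we have $\bigl\lVert f-|f|\,f'/|f'|\bigr\rVert_1\le2\norm{f-f'}_1$. When $f'=0$, the bound holds with any distribution in place of $f'/|f'|$. Apply it to $f(a)=p^*(xa)$ and $f'(a)=h(xa)_+$, and sum over the prefixes $x$ of length $i$:
\[
\sum_{x}p^*(x)\,\norm{p^*(\cdot\mid x)-\hat p(\cdot\mid x)}_1\le2\sum_{x,a}|p^*(xa)-h(xa)|\le12\delta .
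\]
Replacing the conditional distributions of $p^*$ by those of $\hat p$ one position at a time, starting from the last, gives $\norm{p^*-\hat p}_1\le12n\delta$. Since $\norm{p_0-p}_1$ and $\norm{q_0-q}_1$ are at most $2\delta$,
\begin{align*}
\norm{p_0-\hat p}_1&\le\norm{p_0-p}_1+\norm{p-h}_1+\norm{h-p^*}_1+\norm{p^*-\hat p}_1\\
&\le\norm{p_0-q_0}_1+14\delta+12n\delta\le\norm{p_0-q_0}_1+\epsilon .
\end{align*}
We excluded four events of probability $\le0.01$ each: failure in Lemma~\ref{lem:eval}, failure in Lemma~\ref{lem:ref}, failure of \eqref{eq:final}, and a difference between the real and ideal runs.

\paragraph{Time and queries.}
The quantities $L$, $1/\lambda$, $B$, $K$ and $1/\tau$ are $N^{\cO(1)}$, so $1/\theta_0=N^{\cO(d)}$. A call to \textsc{Find-atom} always has one target. It passes $m=\lceil1/\theta_0\rceil$ targets to its first call of \textsc{Find-frame}, and at most $\lceil8Km/\theta_0\rceil$ to its second. Thus the lists do not grow from level to level. All list lengths, loop counts, sample sizes and inverse accuracies are bounded by a single $Z=N^{\cO(d)}$. In particular:
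\begin{itemize}
\item A call to \textsc{Find-atom} at level $j$ leads to $Z^{\cO(1)}$ estimates and calls to \textsc{Find-atom} at level $j-1$. There are $Z^{\cO(d)}$ calls and estimates in total, so $\cO(d\log Z)$ repetitions in Lemma~\ref{lem:mom} suffice.
\item An atom or reference measure of level $j$ is built from $Z^{\cO(1)}$ such objects of level $j-1$. Evaluating or sampling it takes $Z^{\cO(1)}$ operations, evaluations of $p$, and evaluations or samples of those objects. Hence it takes time $Z^{\cO(d)}$.
\item A target passed to level $j-1$ is evaluated with $Z^{\cO(1)}$ evaluations of the calling target, of atoms, and of reference measures. Hence every target is evaluated in time $Z^{\cO(d)}$.
\end{itemize}
The total time, the number of queries and the size of $h$ are therefore $Z^{\cO(d)}=N^{\cO(\log^2n)}$. These bounds do not depend on the source or on the estimates being accurate. If an operation is undefined, which requires an inaccurate estimate or the absence of a top region, the algorithm stops and outputs the uniform distribution. The output is specified by the formula $h$ alone, so it needs no access to the source. \qed

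\subsection{Proofs of Corollaries~\ref{cor:pcfg} and~\ref{cor:test}}\label{app:cor}
\begin{proof}[Proof of Corollary~\ref{cor:pcfg}]
By adding $\cO(s)$ nonterminals whose rules have probability one, we may assume that each right-hand side is empty, a terminal, or one or two nonterminals. For each nonterminal $X$ and interval $I\subseteq[n]$, let $g_{X,I}$ be the distribution of the string derived from $X$, given that it has length $|I|$, placed on the coordinates $I$. Omit it if that length has probability zero.

Let $|I|\ge2$. In a derivation, the lowest node that derives the whole string has two children, both of which derive nonempty strings. Condition on their labels $Y,Y'$, on the intervals $I_1,I_2$ they occupy, and on the derivation outside their subtrees. The two strings are then independent, with distributions $g_{Y,I_1}$ and $g_{Y',I_2}$. So the $g_{X,I}$ form a circuit of size $\cO(sn^2)$ over the intervals. Apply Theorem~\ref{thm:main} with $q=p$ and $D=1$.

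For the unconditioned distribution, let $p$ be the distribution of the string after it is truncated, or padded with a new blank symbol, to length $n$. Prefix queries to $p$ are simulated by prefix queries to the source. Let $q$ be $p$ conditioned on the original length being $\le n$. It is a mixture, over that length, of products of a gate $g_{X,I}$ with a point mass on blanks, so it is again a circuit of size $\cO(sn^2)$ over the intervals. Moreover $q\le2p$ and $\norm{p-q}_1\le\epsilon/4$. Apply Theorem~\ref{thm:main} with $D=2$ and accuracy $\epsilon/2$, and end each generated string at its first blank. Truncation contributes at most another $\epsilon/4$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:test}]
Run \textsc{Learn-circuit} with $D=1$ and accuracy $\epsilon/4$. Lemma~\ref{lem:eval} holds for every source, so with probability $\ge0.99$ we have $\norm{p-\tilde p}_1\le\epsilon/8$. Both $\tilde p$ and $\hat p$ can be evaluated, and
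\[
\norm{\tilde p-\hat p}_1=2\,\EE_{z\sim\tilde p}\bigl(1-\hat p(z)/\tilde p(z)\bigr)_+ .
\]
Thus $\cO(\epsilon^{-2})$ samples of $\tilde p$ determine this distance within $\epsilon/8$ with probability $\ge0.99$. The result is then within $\epsilon/4$ of $\norm{p-\hat p}_1$. Output $\hat p$ if it is at most $\epsilon/2$, and \texttt{reject} otherwise.
\end{proof}

\end{document}
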